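# Polyannuli and potentially crystalline deformations of wild type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a finite unramified extension of $\mathbb Q_p$ and $\bar\rho$ a sufficiently generic two-dimensional mod $p$ representation of $G_F$. We determine the irreducible components of the potentially crystalline deformation rings of $\bar\rho$, for all regular Hodge–Tate weights and all inertial types that are sums of two characters with wildly ramified ratio. The components are indexed by explicit lattice points in a parallelepiped. Each is given by equations $x_hy_h=(\zeta-1)^{a_h}$, where $\zeta$ is a root of unity, so its generic fibre is a product of open annuli and open discs.

## Introduction

Let $p$ be an odd prime, $F$ a finite extension of $\mathbb Q_p$, and $\bar\rho$ a two-dimensional representation of $G_F$ over the residue field of a $p$-adic field $E$. To Hodge–Tate weights $\mathbf k$ and an inertial type $\tau$, Kisin [Ki] attaches a quotient $R(\mathbf k,\tau,\bar\rho)$ of the framed deformation ring. Its points in characteristic zero are the potentially crystalline lifts with these invariants, and its irreducible components govern modularity lifting theorems. The Breuil–Mézard conjecture predicts the multiplicity of its special fibre, but says neither how many components there are nor what they look like.

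Suppose that $F$ is unramified of degree $f$, that the weights are $(0,1)$ and that $\tau$ is tame. For generic $\bar\rho$, the ring is given by equations $x_hy_h=p$ [BM, EGS]. Caruso, David and Mézard [CDM] went beyond the generic case. They computed the Kisin variety from a combinatorial datum, the gene, and proposed that it dictates how the deformation space is assembled from discs and annuli. Le Hung, Mézard and Morra [LMM] then obtained explicit presentations and proved that the gene determines the ring when $p$ is large compared with $f$.

These works diagonalize a tame descent datum on a Breuil–Kisin module, a step that is unavailable for wild types. For $F=\mathbb Q_p$ there are other tools. Rozensztajn [Ro] bounded the complexity of the generic fibre. Recently An [An] used the ghost theorem [LTXZ] to count the components and find their multiplicities, when $p\ge11$, $\bar\rho$ is reducible and very generic, and $\tau$ is a wild principal series type. For $F\neq\mathbb Q_p$, we know of no earlier description of the components for wild types. This article gives one.

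**Theorem 1** (Theorem 2.2.1). *Assume that*

- *$F$ is unramified of degree $f\ge1$;*
- *the Hodge–Tate weights are $(0,k_h)_{h\in\mathbb Z/f}$, with $k_h\ge1$ arbitrary;*
- *$\tau=\eta\oplus\eta'$ is principal or cuspidal, and the wild part of $\eta/\eta'$ has order $p^m$ with $m\ge1$;*
- *$\bar\rho$, which may be irreducible, split or non-split, is generic in the sense of Definition 1.1.1.*

*Then, for $E$ large enough, the irreducible components of $\operatorname{Spec}R(\mathbf k,\tau,\bar\rho)$ are in bijection with an explicit set of sequences $(j_h)$ of rational numbers satisfying $0\le pj_h-j_{h+1}\le p^mk_h$. The ring of each component is a power series ring over*
$$\mathcal O_E[[x_h,y_h: h\in\Sigma]]\big/\big(x_hy_h-(\zeta-1)^{a_h}\big).$$
*Here $\zeta$ is a primitive $p^m$-th root of unity and $\Sigma\subset\mathbb Z/f$ is explicit. The exponent $a_h$ is a positive integer, equal to $1$ exactly when $pj_h-j_{h+1}$ is prime to $p$.*

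**Corollary 2** (Corollary 5.2.1). *Suppose moreover that $\bar\rho$ is irreducible. The rigid space of deformations of type $(\mathbf k,\tau)$ with fixed determinant is a disjoint union of products of $f$ open annuli or discs.*

The number of components grows like $2^fp^{mf}\prod_h k_h/(p^f\mp1)$. The theorem has the following limits. Our genericity condition is not optimized and forces $p\ge211$, so it does not cover all of An's cases. We do not compute the exponents that exceed $1$, nor the way the components meet modulo $p$. Types induced from ramified quadratic extensions are not treated.

The method does not use Breuil–Kisin modules. A lift $V$ has two periods $v,v'$, on which inertia acts by $\eta$ and $\eta'$. They are functions on a perfectoid annulus. The main observation is that wild ramification forces $v$ and $v'$ to be almost orthogonal between the circles where $t$ vanishes, with a bound independent of $m$ and $\mathbf k$. The $j_h$ are the winding numbers of $v$ between these circles. Around each circle, a Birkhoff factorization then gives a normal form that depends only on the $j_h$, up to diagonal conjugation. This conjugation sweeps out an annulus or a disc. Hence each sequence $(j_h)$ carries at most one component, and the lower bound of Gee and Kisin shows that each carries exactly one.

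Several techniques are borrowed. The estimates of §3.1 are an explicit form of the Tate–Sen method [CC, BC]. The contraction in §4.2 is akin to arguments in [KL] and [LMM]. Matching a local upper bound with a lower bound from patching goes back to Kisin, and is used in [Ba].

In §1 we set up period rings and $(\varphi,\Gamma)$-modules. In §2 we define the sequences $(j_h)$, state the theorem precisely and give examples. The periods are studied in §3, and the components are constructed in §4. In §5 we count them and examine the exponents.

## 1. Deformations and $(\varphi,\Gamma)$-modules

All fields lie in $\overline{\mathbb Q}_p$. The coefficient field $E$ has uniformizer $\varpi$ and residue field $k_E$, and is enlarged whenever convenient. A bar denotes reduction modulo $\varpi$.

### 1.1. The data: representation, type and weights

Let $F$ be unramified of degree $f$, with inertia group $I_F$ and unramified quadratic extension $F'$. Put $q=p^f$ and $e=q^2-1$. For $a\in\mathbb Q$, let $\theta(a):I_F\to\overline{\mathbb F}_p^\times$ be the reduction of $g\mapsto g(p^a)/p^a$. For each $h\in\mathbb Z$, the map $a\mapsto\theta(a/p^h)$ identifies $\mathbb Z_{(p)}/\mathbb Z$ with the group of tame characters.

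Let $\chi_1,\chi_2$ be the characters of $I_F$ in $\bar\rho^{\rm ss}$. If $\bar\rho$ is reducible and non-split, $\chi_1$ is that of the subrepresentation. Define $c_h\in\mathbb Z_{(p)}\cap[0,1)$ by $\theta(c_h/p^h)=\chi_1/\chi_2$, so that $c_{h+1}=pc_h-\lfloor pc_h\rfloor$.

**Definition 1.1.1.** Put $\delta=100/(p-1)$. We call $\bar\rho$ *generic* if $\delta\le c_h\le1-\delta$ for all $h$.

This holds if all base-$p$ digits of $c_0$ lie in $[100,p-101]$. We assume throughout that $\bar\rho$ is generic. Then $p\geq 211$, and $c_h+i$ is a $p$-adic unit for every integer $i$ with $|i|<100$.

The type $\tau=\eta\oplus\eta'$ is *principal* if $\eta,\eta'$ extend to $G_F$, and *cuspidal* if Frobenius exchanges them. The wild part of $\eta/\eta'$ has order $p^m>1$. After a twist of $p$-power order, we may assume that the wild parts of $\eta,\eta'$ are $\eta_w,\eta_w^{-1}$, with $\eta_w$ of order $p^m$. Let $\zeta$ be a primitive $p^m$-th root of unity and $\pi=\zeta-1$. **We normalize the valuation by $\operatorname{val}(\pi)=1$**, so that $\operatorname{val}(p)=(p-1)p^{m-1}$.

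The cyclotomic character has weight $-1$. The weights at the embedding $\varphi^{m-1-h}:F\to E$ are written $(0,k_h)$, with $k_h\ge1$. All regular weights reduce to these by twisting. Put
$$K_h=\sum_{i\ge0}k_{h+i}\,p^{m-1-i}\in p\mathbb Z_{(p)}.$$
We assume the necessary condition on determinants, $\chi_1\chi_2\,\theta(K_0)=\bar\eta\bar\eta'$.

By [Ki], the ring $R=R(\mathbf k,\tau,\bar\rho)$ is reduced and flat over $\mathcal O_E$, and $R[1/p]$ is regular of pure dimension $f+4$. Call a lift *non-degenerate* if none of its $f$ Hodge lines is an eigenline for $\tau$. The Hodge lines deform freely [Ki, §3.3], so these lifts are Zariski dense.

### 1.2. Period rings

We take $E\supset F'(\zeta)$, with maximal unramified subfield $E_0$, and put $G=G_{E_0}$. Let $\nu$ be the valuation of $\mathbb C_p^\flat$ with $\nu(p^\flat)=1$. On $E\otimes_{\mathcal O_{E_0}}W(\mathbb C_p^\flat)$, set
$$w_r\Big(\sum\varpi^n[z_n]\Big)=\inf_n\big(n\operatorname{val}\varpi+(p-1)r\,\nu(z_n)\big).$$
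Let $B_I$ be the ring of functions on the annulus $r\in I$, understood to be bounded if $0\in I$ [FF, Ch. 1].

The $w_r$ are $G$-invariant valuations. The function $r\mapsto w_r(z)$ is concave, and it is affine if $z$ is a unit. If $w_0(z)=0$, its slope at $0$ is $(p-1)\nu(\bar z)$. For vectors and matrices we take the minimum over entries. On $V\otimes_EB_I$ we use a basis of a given stable lattice $T\subset V$.

Let $\underline\zeta\in\mathbb C_p^\flat$ be a compatible system of primitive $p^n$-th roots of unity and $t=\log[\underline\zeta]$. The zeros of $t$ lie on the circles $r=p^h$. There they are the zeros of $p-[p^\flat]^{p^{m-1-h}}$, and they see the Hodge filtration at the embedding $\varphi^{m-1-h}$. Put
$$X_h=[\underline\zeta^{1/p^{h+1}}]-1,\qquad Y_h=\prod_{a\in\mu_{p-1}}\big((1+X_h)^a-1\big),\qquad I_h=\Big[\frac{p^h}{10},\frac{p^h}5\Big].$$
Choose roots $Y_h^{1/e}$ compatible with $\varphi(Y_{h+1})=Y_h$. For $r\le p^h/3$ we have $w_r(X_h)=r/p^h$ and $w_r(Y_h)=(p-1)r/p^h$. In this range, let $\Lambda_{h,I}\subset B_I$ be the ring of Laurent series in $Y_h^{1/e}$ over $E$ converging on $I$. On it, $w_r$ is the Gauss valuation. It contains $X_h$, and it contains $t$ if $0\notin I$.

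Let $H\subset G$ be the stabilizer of $Y_0^{1/e}$. Then $G/H=\mu_e\times\Gamma$, where $\Gamma\simeq\mathbb Z_p$ is generated by an element $\gamma$ of cyclotomic character $1+p$. Let $H_c$ be the preimage of $\mu_e$. For $Y=Y_h$,
$$\gamma(Y)/Y\in\mathbb Z_p[[Y]],\qquad\gamma(Y)/Y\equiv1+Y\pmod{(p,Y^2)}.\tag{1}$$
Choose an arithmetic Frobenius $g_0\in G_F$ fixing $Y_0^{1/e}$, and put $\Phi=g_0^{-1}\varphi^f$. This operator is $E$-linear on $V\otimes B_{(0,\infty)}$, and it sends $Y_{h+f}^a$ to $Y_h^a$.

Fix a basis $\mathbf e$ of $\bar\rho^{\rm ss}$ on which $I_F$ acts by $(\chi_1,\chi_2)$. For $E_0$ large, $G$ acts on it through $\mu_e$. Let $\Pi_0$ be a monomial lift of the matrix $\bar\rho^{\rm ss}(g_0)^{-1}$.

### 1.3. Étale $(\varphi,\Gamma)$-modules

A basis is *adapted* if $\mu_e$ acts on its two vectors by the Teichmüller lifts of $\chi_1,\chi_2$. The matrices between adapted bases over $\Lambda_{h,I}$ are called *matrices of level $h$*. Their exponents lie in $\mathbb Z$ on the diagonal, in $-c_h+\mathbb Z$ at $(1,2)$, and in $c_h+\mathbb Z$ at $(2,1)$. Thus the constant term is diagonal, and every nonzero exponent has absolute value at least $\delta$.

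A matrix is *positive*, *negative* or *non-positive* if all its exponents are. Modulo $\varpi$, its *order* is its least exponent. We use two elementary facts.

**(M1)** Let $r\le r'$. If $Q$ is positive of level $h$, then $w_{r'}(Q)\ge w_r(Q)+100(r'-r)/p^h$. If $Q$ is negative, then $w_r(Q)\ge w_{r'}(Q)+100(r'-r)/p^h$.

**(M2)** If $w_r(Q-1)\ge\lambda>0$ on $I$, then $Q=Q_+Q_-$, with $Q_+-1$ positive, $Q_--1$ non-positive, and $w_r(Q_\pm-1)\ge\lambda$ on $I$. The factors are $1$-Lipschitz in $Q$. The same holds in the opposite order. This follows by successive approximation.

Let $S$ be a $p$-adically complete flat $\mathcal O_E$-algebra, and let $\Pi\in\mathrm{GL}_2(S)$ be monomial of the same shape as $\Pi_0$. A sequence of matrices is *periodic* if $\Phi(Q_{h+f})=\Pi^{-1}Q_h\Pi$. For a morphism between objects with matrices $\Pi,\Pi'$, we require $\Phi(Q_{h+f})=\Pi'^{-1}Q_h\Pi$ instead.

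**Definition 1.3.1.** A *system* over $S$ is a periodic sequence of matrices $P_h$ of level $h+1$, such that $P_h^{\pm1}$ has coefficients in $S$, converges on $[0,p^h/5]$, and satisfies $w_r(P_h^{\pm1})\ge-1$ on $I_h$.

By concavity, $w_r(P_h^{\pm1})\ge-5r/p^h$. So $\bar P_h^{\pm1}$ has order greater than $-6$.

A system describes an étale $\varphi$-module with tame descent datum. Its components have adapted bases $\mathbf d_h$ with
$$\mathbf d_h=\mathbf d_{h+1}P_h,\qquad\Phi(\mathbf d_{h+f})=\mathbf d_h\Pi.$$
An action of $\gamma$ is a periodic sequence of integral matrices $C_h$ of level $h$ with
$$C_{h+1}=P_hC_h\gamma(P_h)^{-1}.\tag{2}$$
If $\bar C_h-1$ is positive, it extends continuously to $\Gamma$. Fontaine's equivalence [Fo] then gives a representation of $G_F$ over each complete noetherian local $S$-algebra with finite residue field.

**Lemma 1.3.2.** *Let $P,P'$ be systems. Let $Q_h$ be a periodic sequence of matrices of level $h$ over $S[1/p]$, converging on $(0,p^h/5]$, with $Q_{h+1}=P'_hQ_hP_h^{-1}$. If $w_r(Q_h-1)>0$ on $I_h$, then $Q_h$ is integral and $\bar Q_h-1$ is positive.*

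*Proof.* On $I_{h-n}$ the recursion gives $w_r(Q_h)\ge-2\sum p^{-i}>-3$. Letting $n\to\infty$ shows that the coefficients of $Q_h$ are bounded. The non-positive part of $Q_h-1$ is divisible by $\varpi$, by hypothesis. The number $w_0(Q_h)$ does not depend on $h$. If it were negative, rescaling and reducing would give nonzero positive matrices, with orders $o_h$ satisfying $o_{h+1}\ge po_h-12>o_h$. This contradicts periodicity. ∎

Over a $k_E$-algebra, a *standard system* is a periodic sequence
$$P_h=\begin{pmatrix}1&x_hY_{h+1}^{-c_{h+1}}\\ y_hY_{h+1}^{c_{h+1}-1}&1\end{pmatrix},\qquad x_hy_h=0.\tag{3}$$

**Lemma 1.3.3.** *An isomorphism $(Q_h)$ between standard systems is a constant diagonal matrix independent of $h$.*

*Proof.* The matrices (3) and their inverses are non-positive of order greater than $-1$. If $Q_h$ had order $o_h<0$, then $o_{h+1}<po_h+2<o_h$, contradicting periodicity. So $Q_h=Q_h^0+Q_h^+$, with $Q_h^0$ constant and $Q_h^+$ positive. At level $h+1$, the order of $Q_h^+$ is at least $100$. Hence $Q_{h+1}^+=P'_hQ_h^+P_h^{-1}$, and the orders of the $Q_h^+$ increase strictly unless these vanish. Thus $Q_h^+=0$, and constant terms give $Q_{h+1}=Q_h$. ∎

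**Lemma 1.3.4.** *If $\bar\rho$ is reducible, it is given by a standard system with all $y_h=0$ and with $C_h-1$ positive.*

*Proof.* Given $(x_h)_{0\le h<f}$, let $n_h$ be the upper right entry of (3). By (1), $(1-\gamma)n_h$ has positive order. The unipotent matrices $C_h$ with upper right entry $\sum_{i<h}(1-\gamma)n_i$ solve (2). We obtain a linear map from $k_E^f$ to the space of extensions, which is injective by Lemma 1.3.3. That space has dimension $f$, by genericity and Tate's Euler characteristic formula. ∎

The *support* of $\bar\rho$ is the set of $h$ with $x_h\ne0$. For semisimple $\bar\rho$, including irreducible $\bar\rho$, it is empty.

## 2. Labels and equations of the deformation ring

This section introduces the combinatorial datum that indexes the components and states the main theorem. The proof occupies §§3–5.

### 2.1. Labels

**Definition 2.1.1.** A *prelabel* is a sequence $J=(j_h)_{h\in\mathbb Z}$ in $\mathbb Z_{(p)}$ such that:

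1. for each $h$ there is $\iota_h\in\{1,2\}$ with $\theta(j_h/p^h)=\bar\eta/\chi_{\iota_h}$;
2. $j_{h+f}=j_h$ if $\tau$ is principal, and $j_{h+f}=K_h-j_h$ if $\tau$ is cuspidal.

We put $j'_h=K_h-j_h$ and $n_h=pj_h-j_{h+1}$. Then $\theta(j'_h/p^h)=\bar\eta'/\chi_{3-\iota_h}$ and $pj'_h-j'_{h+1}=p^mk_h-n_h$. The number $n_h$ is an integer exactly when $\iota_h=\iota_{h+1}$.

**Definition 2.1.2.** Column $i\in\{1,2\}$ is *closed at $h$* if $n_h=0$ and $\iota_h=i$, or if $n_h=p^mk_h$ and $\iota_h\neq i$. A *label* of $\bar\rho$ is a prelabel such that $0\le n_h\le p^mk_h$ for all $h$, and such that column $2$ is not closed at any $h$ in the support of $\bar\rho$.

A prelabel amounts to a point $(j_0,\dots,j_{f-1})$ in a union of $2^f$ cosets of $\mathbb Z^f$. The affine map $j\mapsto n$ has determinant $q-1$ in the principal case and $q+1$ in the cuspidal case. The number of labels is therefore asymptotic to $2^fq^m\prod k_h/(q\mp1)$ as $m\to\infty$.

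### 2.2. Determination of the components

For a label $J$, let $\Sigma(J)$ be the set of $h\in\{0,\dots,f-1\}$ outside the support of $\bar\rho$ with $0<n_h<p^mk_h$.

**Theorem 2.2.1.** *For $E$ large enough, the irreducible components of $\operatorname{Spec}R$ are in bijection with the labels of $\bar\rho$. The component attached to $J$ is the spectrum of*
$$R_J\simeq\frac{\mathcal O_E[[x_h,y_h:h\in\Sigma(J)]]}{(x_hy_h-\pi^{a_h})}[[z_1,\dots,z_{f+4-|\Sigma(J)|}]].$$
*The $a_h$ are positive integers, and $a_h=1$ if and only if $n_h\notin p\mathbb Z_{(p)}$.*

In particular, each component is a normal complete intersection with reduced special fibre. The normalization of $R$ is $\prod_JR_J$, and $R[1/p]=\prod_JR_J[1/p]$.

### 2.3. First examples

**2.3.1. The field $\mathbb Q_p$.** Let $\tau$ be principal and $\bar\rho$ split. The labels correspond to the integers $n\in[0,p^mk]$ such that the $n$-th power of the mod $p$ cyclotomic character is $\bar\eta/\chi_1$ or $\bar\eta/\chi_2$. The component is formally smooth if $n=0$ or $n=p^mk$, and its special fibre has multiplicity $2$ otherwise. This agrees with [An]. If $p\nmid n$, the equation is $xy=\zeta-1$.

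**2.3.2. The quadratic case.** Let $f=2$, let the weights be $(0,1)$, and take $\bar\rho$ irreducible and $\tau$ principal. The labels are the points of four cosets of $\mathbb Z^2$ in the parallelogram
$$0\le pj_0-j_1\le p^m,\qquad0\le pj_1-j_0\le p^m.$$
With fixed determinant and no framing, an interior point gives a product of two annuli. Exactly one of $n_0,n_1$ is an integer, so a boundary point gives the product of an annulus and a disc.

## 3. The periods of a wild type

Let $V$ be potentially crystalline of type $(\mathbf k,\tau)$, with a stable lattice $T$. The goal of this section is to attach a prelabel to $T$.

Extend $\eta_w$ to $G_{F'}$ by making it trivial on $p$, and extend the tame parts of $\eta,\eta'$ through $\mu_e$. The module $D_{\rm pst}(V)$ provides $v,v'\in V\otimes B_{(0,\infty)}$, unique up to scalars, on which $G$ acts by $\eta,\eta'$. The operator $\Phi$ preserves the lines $Ev,Ev'$ in the principal case and exchanges them in the cuspidal case.

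The vectors $v,v'$ form a basis away from the zeros of $t$. At the zeros on the circle $r=p^h$, the module $V\otimes B$ is generated by $v$, $v'$ and $t^{-k_h}$ times the Hodge line. Counting zeros and using $\Phi$ shows that, for $p^{h-1}<r<p^h$, the function $w_r(v\wedge v')$ has slope $(p-1)K_h/p^h$.

All levels are treated alike after rescaling $r$. We give the proofs at level $0$ and drop that index.

### 3.1. Wild characters

We recall two standard facts [BC, §4]. First, for open subgroups $H_1\subset H_2$ of $H_c$ and $\epsilon>0$, there is an $H_1$-invariant $\alpha\in B_{[0,1/3]}$ of trace $1$ under $H_2/H_1$, with $w_r(\alpha)\ge-\epsilon r$. Second, $\bigcup_n\Lambda_{n,I}$ is dense in $B_I^H$.

For $I\subset(0,1/3]$, write $\lambda\in B_I^H$ as $\sum_a(1+X)^a\lambda_a$, with $a\in\mathbb Z[1/p]\cap[0,1)$ and $\lambda_a\in\Lambda_I$. Put $w'_r(\lambda)=\inf w_r(\lambda_a)$ and $\lambda_\perp=\lambda-\lambda_0$. The function $w'_r$ is $G$-invariant, and $w'_r(\lambda\mu)\ge w'_r(\lambda)+w'_r(\mu)$.

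**Lemma 3.1.1.**

1. *We have $w'_r\le w_r\le w'_r+r$.*
2. *On $\Lambda_I$, the operator $\gamma-1$ raises $w_r$ by at least $(p-1)r$.*
3. *Let $\kappa\in\Lambda_I$ satisfy $w_r(\kappa-1)>r$ on $I$. Then $\gamma-\kappa$ is bijective on $\{\lambda_0=0\}$, and there it raises $w'_r$ by at most $r$.*

*Proof.* The $X_n^i$, for $0\le i<p^n$, form an orthogonal basis of $\Lambda_{n,I}$ over $\Lambda_I$, with valuations in $[0,r)$. They differ from the $(1+X_n)^i$ by a matrix invertible over $\mathbb Z$. This gives the first assertion. The second follows from (1).

For the third, let $a$ have denominator $p^n>1$ and put $\gamma'=\gamma^{p^{n-1}}$. Then $\gamma'$ multiplies $(1+X)^a$ by $(1+X)^b$ with $b\in\mathbb Z_p^\times$. By the second assertion, $\gamma'-1$ is bijective on $(1+X)^a\Lambda_I$ and raises $w'_r$ by exactly $r$. As $\gamma-1$ divides $\gamma'-1$ in $\mathbb Z[\gamma]$, the case $\kappa=1$ follows. The general case is a small perturbation of it. ∎

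The same proof gives these inequalities in $\operatorname{Frac}\Lambda_{n,[r,r]}$. It also gives them in characteristic $p$, with $\nu$ and $1/(p-1)$ in place of $w_r$ and $r$.

**Lemma 3.1.2.** *There are $\omega\in B_{[0,1/3]}$ and $\kappa\in\Lambda_{[0,1/3]}^{\mu_e}$, defined over $F'(\zeta)$, such that $H_c$ acts on $\omega$ by $\eta_w$ and*
$$\gamma\omega=\eta_w(\gamma)\kappa^{-1}\omega,\qquad w_r(\omega-1)\ge1-\tfrac52r,\qquad w_r(\kappa-1)\ge1-\tfrac32r.$$
*Moreover, $\kappa\equiv1+\pi\kappa^{(1)}\pmod{\pi^2}$, where $\kappa^{(1)}$ is a unit of $k_{F'}[[Y]]$.*

*Proof.* Work with $E=F'(\zeta)$, and lift $\gamma$ to $G$. Start with $\omega=\sum\eta_w(g)^{-1}g(\alpha)$, summed over $H_c/(H_c\cap\ker\eta_w)$, with $\epsilon=1/2$. Then $\kappa=\eta_w(\gamma)\omega/\gamma\omega$ is $H_c$-invariant, and $w'_r(\kappa-1)\ge1-\frac32r$.

Solve $(\gamma-1)b=\kappa_\perp$ and replace $\omega$ by $\omega(1+b)$. This replaces $\kappa$ by $\kappa-\kappa\kappa_\perp/(1+\gamma b)$, and so raises $w'_r(\kappa_\perp)$ by at least $1-\frac52r\ge\frac16$. The iteration converges, with the stated bounds.

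The bound on $\kappa$ shows that $\kappa^{(1)}$ has no pole. Suppose that $\nu(\kappa^{(1)})\ge1$. Modulo $\pi^2$, write $\omega\equiv1+\pi[\omega_1]$ and $\eta_w\equiv1+\pi\ell$. The character $\ell:G\to\mathbb F_p$ is ramified, and $g\omega_1-\omega_1-\ell(g)$ has valuation at least $1$ for every $g$.

The element $z=\omega_1^p-\omega_1$ is $H_c$-invariant, with $\nu(z)>-3$ and $\nu((\gamma-1)z)\ge1$. Lemma 3.1.1 gives $\nu(z_\perp)>0$ and $\nu((\gamma-1)z_0)>0$. By (1), the series $z_0\in k_{F'}((Y))$ cannot have a pole of order $1$ or $2$. So $z$ and $\omega_1$ are integral. Then $\ell$ is unramified, a contradiction. ∎

Fix such elements $\omega_h,\kappa_h$ at each level. We arrange that $\Phi(\omega_{h+f})$ equals $\omega_h$ in the principal case and $\omega_h^{-1}$ in the cuspidal case. For $n\ge h$, Lemma 3.1.1(3) at level $n$ shows that $\omega_h/\omega_n\in\Lambda_{n,I}$. Put
$$u_h=\omega_h^{-1}v,\qquad u'_h=\omega_hv'.$$
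These vectors are $H$-invariant, and $\gamma$ multiplies them by $\kappa_h$ and $\kappa_h^{-1}$.

### 3.2. Transversality

**Proposition 3.2.1.** *For $1/200\le r\le1/3$,*
$$\Delta(r):=w_r(v\wedge v')-w_r(v)-w_r(v')\le1+r.$$

*Proof.* Suppose that $\Delta=\Delta(r)>0$. Choose $\lambda\in\operatorname{Frac}B_{[r,r]}$ with $w_r(u'-\lambda u)=w_r(u')+\Delta$. Then $w_r(g\lambda-\lambda)\ge w_r(\lambda)+\Delta$ for $g\in H$.

Approximate $\lambda$ by an element with open stabilizer in $H$, average it against an element $\alpha$ of trace $1$, and approximate again. At the cost of replacing $\Delta$ by $\Delta-\epsilon$, we may thus assume that $\lambda\in\operatorname{Frac}\Lambda_{n,[r,r]}$. Applying $\gamma$ to $u'-\lambda u$ and using Lemma 3.1.1(1) gives
$$w'_r\big((\gamma-\kappa^{-2})\lambda\big)\ge w'_r(\lambda)+\Delta-\epsilon-r.$$
By Lemma 3.1.2, we have $r<w_r(\kappa^{-2}-1)\le1<(p-1)r$. So $\gamma-\kappa^{-2}$ raises $w'_r(\lambda_0)$ by at most $1$, and $w'_r(\lambda_\perp)$ by at most $r$. Hence $\Delta-\epsilon-r\le1$. ∎

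### 3.3. The radius of overconvergence

For a closed interval $I\subset(0,p^h/3]$, put
$$\mathcal D_{h,I}=(V\otimes B_I)\cap\big(\Lambda_{h,I}[1/t]\,u_h\oplus\Lambda_{h,I}[1/t]\,u'_h\big).$$

**Proposition 3.3.1.** *The module $\mathcal D_{h,I}$ is free of rank $2$ and generates $V\otimes B_I$. For $I$ close to $0$, it is the usual $(\varphi,\Gamma)$-module of $V$ over $\Lambda_{h,I}$.*

*Proof.* By [CC], the restriction of $\eta_w$ to $H_c$ has an overconvergent period $\omega^\dagger\equiv1\pmod\varpi$ that generates its usual $(\varphi,\Gamma)$-module, up to duality. Lemma 3.1.1(3) shows that $\omega/\omega^\dagger\in\Lambda_I$ for $I$ close to $0$. By Berger's comparison $D_{\rm cris}=D^\dagger_{\rm rig}[1/t]^\Gamma$ [Be, Thm. 3.6], the vectors $u,u'$ therefore form a basis of $D^\dagger_{\rm rig}(V)[1/t]$. This proves the proposition for $I$ close to $0$.

Now let $I$ be arbitrary. Applying a power of $\Phi$ shows that $\mathcal D_{n,I}$ generates $V\otimes B_I$ for some $n$. This module lies between $L=\Lambda_{n,I}u\oplus\Lambda_{n,I}u'$ and $t^{-k}L$, where $k=\max k_h$.

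The space $t^{-k}L/L$ is finite-dimensional, and is a direct sum over the circles on which $t$ vanishes. Consider the summand of radius $r$. By Lemma 3.1.1, the eigenvalues of $\gamma-1$ have valuation greater than $r$ on its part of level $0$, and at most $r$ on the complementary part. So the projector $\lambda\mapsto\lambda_0$ acts on this summand as a polynomial in $\gamma$, and hence preserves $\mathcal D_{n,I}$. As $\mathcal D_{n,I}$ is also stable under the $(1+X)^{-a}$, we get $\mathcal D_{n,I}=\Lambda_{n,I}\otimes\mathcal D_{0,I}$. Freeness holds because $\Lambda_I$ is principal. ∎

### 3.4. Frames

For a prelabel $J$, a *$J$-frame of level $h$* is an adapted basis $\mathbf f_h$ of $\mathcal D_{h,I_h}$ whose vectors are constant multiples of $Y_h^{-j_h}u_h$ and $Y_h^{-j'_h}u'_h$. The first of these is in position $\iota_h$. The element $\gamma$ acts on any such frame by a diagonal matrix $D_h$ that depends only on $J$. Its entries are
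$$\kappa_h(\gamma Y_h/Y_h)^{-j_h}\quad\text{and}\quad\kappa_h^{-1}(\gamma Y_h/Y_h)^{-j'_h}.$$
The *period matrix* of a basis of $V\otimes B_I$ is its matrix in a basis of $T$.

**Proposition 3.4.1.** *Suppose that $T$ lifts $\bar\rho^{\rm ss}$. Then the integral $(\varphi,\Gamma)$-module of $T$ has adapted bases $\mathbf d_h$ lifting $\mathbf e$, with $\Phi(\mathbf d_{h+f})=\mathbf d_h\Pi_0$, such that:*

1. *the period matrix $U_h$ of $\mathbf d_h$ converges for $r<p^h/3$, and $w_r(U_h^{\pm1})\ge-4r/p^h$;*
2. *there are a prelabel $J$ and $J$-frames $\mathbf f_h=\mathbf d_h(1+R_h)$, with $w_r(R_h)\ge5$ on $I_h$.*

*Proof.* It suffices to treat $0\le h<f$ and then transport the result by $\Phi$.

*Step 1: a basis orthogonal at both ends.* The $\mathcal D_I^{\mu_e}$ form a vector bundle on $0<r\le1/3$, which is free by Lazard's theorem. An invertible matrix over the Robba ring is the product of one invertible on the open disc and one invertible over the bounded Robba ring [Ke, Prop. 6.5]. So the bundle has a basis lying in $D^\dagger(V)$.

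Take the span of this basis over the bounded functions on $0<r<1/3$. It carries two valuations, namely $w_0$ and
$$w^*(\lambda u+\lambda'u')=\min\big(w_{1/3}(\lambda u),\,w_{1/3}(\lambda'u')\big).$$
After enlarging $E$, both take values in $\operatorname{val}(E^\times)$, and $w_{1/3}(Y)=n\operatorname{val}\varpi$ for an integer $n$.

The common unit ball is a reflexive module over $\mathcal O_E[[Y,Y']]/(YY'-\varpi^n)$. This ring is the degree zero part of the regular ring $\mathcal O_E[[y,y']]/(yy'-\varpi)$, graded by $\mathbb Z/n$. Graded reflexive modules over the latter have homogeneous bases. So the unit ball is a direct sum of two modules of rank one. We obtain a basis $d_1,d_2$ orthogonal for both valuations, which we normalize by $w_0(d_i)=0$.

*Step 2: the bound on $U$.* The function
$$\Delta_1(r)=w_r(d_1\wedge d_2)-w_r(d_1)-w_r(d_2)$$
is convex and vanishes at $0$. Its limit at $1/3$ is at most $\Delta(1/3)\le4/3$. Hence $\Delta_1(r)\le4r$, and in particular
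$$\nu(\bar d_1\wedge\bar d_2)-\nu(\bar d_1)-\nu(\bar d_2)\le4/(p-1)<\delta.$$
The two coordinates of $\bar d_i$ in the basis $\mathbf e$ have valuations differing by at least $\delta$. So the leading terms of $\bar d_1$ and $\bar d_2$ lie on different vectors of $\mathbf e$.

Multiply the $d_i$ by powers of $Y^{1/e}$ and reorder them, so that they form an adapted basis with $\nu(\bar d_i)=0$. Then $w_r(d_1\wedge d_2)=0$, and $w_r(d_i)\le0$ by concavity. Therefore $w_r(d_i)\ge-4r$. Finally, multiply by an invertible integral matrix without negative exponents, so that the basis lifts $\mathbf e$. This proves the first assertion.

*Step 3: comparison with the periods.* Write $(u,u')=\mathbf dQ$, and let $Q^1,Q^2$ be the columns of $Q$. On $[1/200,1/3)$, the function
$$\Delta_2(r)=w_r(\det Q)-w_r(Q^1)-w_r(Q^2)$$
is convex, and $0\le\Delta_2(r)\le\Delta(r)+8r\le1+9r$. Its slopes on $[1/20,1/4]$ therefore lie in $[-24,48]$.

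Distinct exponents in a column of $Q$ differ by at least $\delta$, so any change of slope of $\Delta_2$ is at least $100$. Hence a single monomial dominates each column on $[1/20,1/4]$. On $[1/10,1/5]$, every other term of that column has valuation larger by at least $100/20=5$. The two dominant monomials lie in different rows, since $\Delta_2<5$.

Let $j_0,j'_0$ be their exponents. The action of $\mu_e$ gives condition (1) of Definition 2.1.1, and the slope of $w_r(\det Q)$ gives $j_0+j'_0=K_0$. Dividing $u,u'$ by the dominant monomials gives the frame. Transport by $\Phi$ gives condition (2). ∎

## 4. The computation of the components

This section shows that each prelabel carries at most one component, and that this component has the shape given in Theorem 2.2.1.

### 4.1. A normal form around each circle

Let $\mathcal M_h$ be the module $\mathcal D_{h+1}$ over $[p^h/10,\,p^{h+1}/5]$. This interval has ends $I_h$ and $I_{h+1}$, and $t$ vanishes on it only at $r=p^h$. As a lattice in the span of $u_{h+1},u'_{h+1}$, the module $\mathcal M_h$ depends only on one Hodge line. So for non-degenerate $V$, it does not depend on $V$, up to rescaling $v$ and $v'$.

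**Definition 4.1.1.** A *$J$-gauge* of $V$ consists of $J$-frames $\mathbf f_h$ with $\Phi(\mathbf f_{h+f})=\mathbf f_h\Pi$, where $\Pi\in\mathrm{GL}_2(\mathcal O_E)$, and of adapted bases $\mathbf b_h$ of $\mathcal M_h$, such that
$$\mathbf f_h=\mathbf b_hN_h\ \text{ on }I_h,\qquad\mathbf b_h=\mathbf f_{h+1}M_h\ \text{ on }I_{h+1},$$
with $N_h^{\pm1}-1$ negative and $M_h^{\pm1}-1$ positive. The gauge is *good* if $N_h^{\pm1}$ is integral and
$$w_r(N_h^{\pm1})\ge-1\ \text{ on }I_h,\qquad w_r(M_h-1)\ge3\ \text{ on }I_{h+1}.$$
It is *very good* if both inequalities hold with a margin of $1/10$.

Computing the matrix of $\gamma$ in $\mathbf b_h$ at both ends gives an identity of Laurent series:
$$N_hD_h\gamma(N_h)^{-1}=M_h^{-1}D_{h+1}\gamma(M_h).\tag{4}$$

**Lemma 4.1.2.** *For non-degenerate $V$, the pair $(N_h,M_h)$ depends only on $J$ and $h$, up to simultaneous conjugation by a constant diagonal matrix.*

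*Proof.* Given two $J$-gauges, identify the two modules $\mathcal M_h$. The frames then satisfy $\mathbf f'_h=\mathbf f_hA$ and $\mathbf f'_{h+1}=\mathbf f_{h+1}A'$, with $A,A'$ constant and diagonal. The matrix from $\mathbf b_h$ to $\mathbf b'_h$ equals both $N_hAN_h'^{-1}$ and $M_h^{-1}A'M'_h$. It has neither positive nor negative exponents, so it equals $A=A'$. ∎

The same argument shows that the $N_h$ and $M_h$ are periodic.

**Proposition 4.1.3.** *In the situation of Proposition 3.4.1, multiplying the frames by suitable diagonal matrices congruent to $1$ gives a very good $J$-gauge, with $\bar N_h=1$ and $\bar\Pi=\bar\Pi_0$.*

*Proof.* The matrix $P=U_{h+1}^{-1}U_h$ is congruent to $1$ modulo $\varpi$, and $w_r(P^{\pm1})\ge-0.81$ on $I_h$. Factor $P=P_+P_-$ by (M2) at $r=0$. As $P_+^{\pm1}$ is integral without negative exponents, $P_-$ satisfies the same bounds as $P$.

Put $\mathbf b'=\mathbf d_{h+1}P_+$. Then
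$$\mathbf f_{h+1}=\mathbf b'(1+R'),\qquad\mathbf f_h=\mathbf b'(1+R'')P_-.$$
Here $w_r(R')\ge5$ on $I_{h+1}$ by (M1), and $w_r(R'')\ge5-1.62$ on $I_h$.

Factor $1+R'=Q_-Q_+$ on $I_{h+1}$, and then $Q_-^{-1}(1+R'')=Q'_+Q'_-$ on $I_h$. Both $Q_-$ and $Q'_+$ converge on the whole interval. The basis $\mathbf b_h=\mathbf b'Q_-Q'_+$ satisfies
$$\mathbf b_h=\mathbf f_{h+1}Q_+^{-1}Q'_+,\qquad\mathbf f_h=\mathbf b_hQ'_-P_-.$$
These matrices have the required bounds. It remains to absorb the constant terms of the $Q'_-P_-$ into the frames, successively in $h$. The argument of Lemma 4.1.2 shows that the resulting $\Pi$ does not depend on $h$. ∎

**Lemma 4.1.4.** *Suppose that a non-degenerate $V$ has a $J$-gauge. Then $0\le n_h\le p^mk_h$. Column $i$ is closed at $h$ if and only if its off-diagonal entry vanishes in both $N_h$ and $M_h$.*

*Proof.* On $I_h$, the series $(\omega_h/\omega_{h+1})(Y_h/Y_{h+1}^p)^{j_h}$ is close to $1$. Factor it as $\lambda_+\lambda_-$ by (M2). Consider the coordinate vector of $\lambda_+^{-1}Y_{h+1}^{-j_{h+1}}u_{h+1}$ in the basis $\mathbf b_h$. Up to constants, it equals

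- column $\iota_{h+1}$ of $\lambda_+^{-1}M_h^{-1}$, on $I_{h+1}$;
- column $\iota_h$ of $Y_{h+1}^{n_h}\lambda_-N_h$, on $I_h$.

Its exponents therefore lie in $[0,n_h]$, so $n_h\ge0$. If $n_h=0$, the vector is constant, and the off-diagonal entries of column $\iota_h$ vanish.

Conversely, suppose that they vanish in column $\iota_{h+1}$. Then $u_{h+1}$ is a multiple of the corresponding vector of $\mathbf b_h$. The multiplier is a unit, because $V$ is non-degenerate. Its valuation thus has the same slope at both ends, which gives $n_h=0$.

The same arguments apply to $u'_{h+1}$, with $p^mk_h-n_h$ in place of $n_h$. ∎

### 4.2. From gauges to representations

A *good datum* over $S$ is a periodic sequence $(N_h,M_h)$, together with its matrix $\Pi$, that satisfies (4) and the conditions on $N_h,M_h$ in the definition of a good gauge.

**Proposition 4.2.1.** *A good datum defines a system $P_h\equiv N_h\pmod\varpi$, with an action of $\gamma$ for which $\bar C_h-1$ is positive. The construction is compatible with base change.*

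*Suppose moreover that $S=\mathcal O_E$, and that each $(N_h,M_h)$ is diagonally conjugate to the corresponding pair of a $J$-gauge of a non-degenerate representation. Then the resulting representation $V'$ is non-degenerate of type $(\mathbf k,\tau)$, and the datum comes from a gauge of $V'$. On $I_h$, the basis $\mathbf d_h$ and its period matrix $U_h$ satisfy*
$$w_r(\mathbf f_h^{-1}\mathbf d_h-1)\ge3,\qquad w_r(U_h^{\pm1})\ge-3/2.$$

*Proof.* Glue free modules with bases $\mathbf b_h$ by the rule $\mathbf b_{h-1}=\mathbf b_hN_hM_{h-1}$ on $I_h$. By (4), $\gamma$ acts on the result.

Consider sequences $Z_h$ of level $h+1$, with $Z_h-1$ positive and $w_r(Z_h-1)\ge3$ on $I_{h+1}$. For such a sequence, use (M2) on $I_h$, with $\lambda=1$, to write
$$N_hM_{h-1}Z_{h-1}N_h^{-1}=Z'_hQ_{h,-}.$$
Conjugation by $N_h$ loses at most $2$. By (M1), passing from $I_h$ to $I_{h+1}$ gains at least $9$. So $Z\mapsto Z'$ is a contraction, and its unique fixed point is periodic.

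The bases $\mathbf d_{h+1}=\mathbf b_hZ_h$ have transition matrices $P_h=Q_{h,-}N_h$. These form a system congruent to $(N_h)$. On $I_h$ we have $\mathbf d_h=\mathbf f_hM_{h-1}Z_{h-1}$, so $w_r(C_h-1)>0$ there. Lemma 1.3.2, applied to $\gamma(P)$ and $P$, gives the first assertion.

Now let $S=\mathcal O_E$. The $\mathbf d_h$ span an étale module over the bounded Robba ring, so their period matrices are overconvergent [CC]. These extend to $r\le p^h/5$ through $U_h=U_{h+1}P_h$. Since $w_r(U_{h+nf}^{\pm1})=w_{r/q^n}(U_h^{\pm1})$ tends to $0$, we get $w_r(U_h^{\pm1})\ge-p/(p-1)$ on $I_h$.

Thus $V'\otimes B$ is obtained by gluing the $\mathcal M_h\otimes B$ along maps that multiply $v$ and $v'$ by constants. After rescaling, these vectors extend to global periods of $V'$ with characters $\eta,\eta'$. By [Be], $V'$ is potentially crystalline of type $\tau$. Its weights and its non-degeneracy are read off from the $\mathcal M_h$. ∎

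**Remark 4.2.2.** Applied to the gauge of Proposition 4.1.3, this construction returns $T$, with its identification modulo $\varpi$. Indeed, the old and new bases are both close to $\mathbf f_h$ on $I_h$, so Lemmas 1.3.2 and 1.3.3 apply.

**Lemma 4.2.3.** *Let $\mathbf d_h,\mathbf d'_h$ be bases for the same lattice, with the same reduction, each given by Proposition 3.4.1 or 4.2.1. Then the two prelabels agree, and the frames differ by diagonal matrices congruent to $1$.*

*Proof.* The matrix $Q$ between the bases is congruent to $1$ modulo $\varpi$, and $w_r(Q)\ge-3$ at $r=p^h/5$. By (M1), $w_r(Q-1)>0$ at $r=p^h/10$. The same then holds for the matrix between the frames. That matrix is monomial, and its nonzero entries are constants times powers of $Y_h$. So it is a constant diagonal matrix congruent to $1$. ∎

### 4.3. The family attached to a label

Call a prelabel $J$ *realized* if Proposition 3.4.1 attaches it to a non-degenerate lift of $\bar\rho^{\rm ss}$. By Lemma 4.1.4, it is then a label of $\bar\rho^{\rm ss}$. Fix such a lift and its gauge.

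Fix $h$, and write $Y=Y_{h+1}$ and $c=c_{h+1}$. Let $x_h^0$ be the coefficient of $Y^{-c}$ in the $(1,2)$ entry of $N_h$, and let $y_h^0$ be that of $Y^{c-1}$ in the $(2,1)$ entry.

**Proposition 4.3.1.** *Suppose that column $2$ is not closed at $h$. Then $x_h^0\neq0$. The diagonal conjugate of $(N_h,M_h)$ for which this coefficient is $1$ is good, and the $(1,2)$ entry of its first matrix reduces to $Y^{-c}$. The analogous statement holds for column $1$, $y_h^0$ and $Y^{c-1}$.*

*Proof.* We first show that any good datum obtained by diagonal conjugations, with all $\bar N_i=1$ and the same $\Pi$, is very good. By Proposition 4.2.1, it is a gauge of a lift of $\bar\rho^{\rm ss}$. That lift also has a very good gauge, by Proposition 4.1.3. By Lemmas 4.2.3 and 4.1.2, the two differ by diagonal units.

Now conjugate $(N_h,M_h)$, and periodically its translates, so as to lower the valuation of the $(1,2)$ entries. Proceed by steps of $1/10$, shortening a step if $N_h$ would cease to be integral. After each step the datum is good. As long as $\bar N_h=1$ it is again very good, and we can continue.

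If the process never stopped, the $(1,2)$ entries of $N_h$ and $M_h$ would both vanish, contrary to Lemma 4.1.4. So we reach a good datum in which $\bar N_h$ is upper unipotent, with a nonzero $(1,2)$ entry $\bar n$.

At level $h+1$, the matrix $\bar C_h-1$ has order at least $100$. Since $\bar C_{h+1}-1$ is positive, (2) shows that $(1-\gamma)\bar n$ has positive order. The leading exponent of $\bar n$ is $-(c+i)$ with $0\le i\le5$, and $c+i$ is a $p$-adic unit. By (1), $(1-\gamma)\bar n$ has order $1-c-i$. Hence $i=0$, and $\bar n$ is a nonzero multiple of $Y^{-c}$. ∎

Put $\beta_h=x_h^0y_h^0$, and for $0\le h<f$ define
$$S_h=\begin{cases}\mathcal O_E\langle x_h,y_h\rangle/(x_hy_h-\beta_h)&\text{if no column is closed at }h,\\ \mathcal O_E\langle x_h\rangle&\text{if column 1 is closed},\\ \mathcal O_E\langle y_h\rangle&\text{if column 2 is closed}.\end{cases}$$
In the first case, $\beta_h$ is nonzero and divisible by $\varpi$.

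Multiply the $(1,2)$ entries of $N_h,M_h$ by $x_h/x_h^0$ and the $(2,1)$ entries by $y_h/y_h^0$, leaving zero entries alone. This operation respects products of the matrices involved and commutes with $\gamma$, so it preserves (4). Over
$$S_J=\Big(\widehat{\bigotimes}_hS_h\Big)\langle z_1^{\pm1},z_2^{\pm1}\rangle,$$
take $\Pi=\Pi_0\operatorname{diag}(z_1,z_2)$ and extend periodically. By Proposition 4.3.1, this is a good datum, and its reduction is the standard system (3).

We obtain a family of representations over $S_J$ with two properties.

- Its $\overline{\mathbb Z}_p$-points with all variables nonzero are non-degenerate of type $(\mathbf k,\tau)$. This is Proposition 4.2.1.
- Every non-degenerate lift of $\bar\rho^{\rm ss}$ with prelabel $J$ is such a point. This follows from Lemma 4.1.2 and Remark 4.2.2.

**Proposition 4.3.2.** *Let $J$ be a realized label of $\bar\rho$. The lifts of $\bar\rho$ in this family lie on a single irreducible component of $\operatorname{Spec}R$. Its ring $R_J$ is a power series ring over $\mathcal O_E[[x_h,y_h:h\in\Sigma(J)]]/(x_hy_h-\beta_h)$. Distinct labels give distinct components.*

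*Proof.* By Lemmas 1.3.3 and 1.3.4 and Definition 2.1.2, $\bar\rho$ is the fibre of the family at a closed point. Complete $S_J$ at that point, and proceed as follows.

- If $\bar\rho$ is irreducible, fix $z_2$. If it is non-split, fix one $x_h$ with $h$ in the support. In both cases, conjugate by the universal element of the formal group of $\mathrm{PGL}_2$.
- If $\bar\rho$ is split, keep all variables and conjugate by $\left(\begin{smallmatrix}1&a\\ b&1\end{smallmatrix}\right)$, with $a,b$ two new formal variables.

This gives a lift of $\bar\rho$ over a domain $R_J$ of the stated shape and of relative dimension $f+4$. Its points of type $(\mathbf k,\tau)$ are dense, so we get a map $R\to R_J$.

This map is injective on tangent spaces. Indeed, by Lemma 1.3.3 over the dual numbers, a tangent vector of $S_J$ that gives the trivial deformation comes from conjugation by the diagonal torus. In the split case the torus fixes the closed point. In the other cases our slice is transverse to its orbit. Finally, the conjugation variables are independent modulo $\operatorname{End}(\bar\rho)$.

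So $R\to R_J$ is surjective, and by dimension it defines a component. The conjugates of the whole completed family by matrices congruent to $1$ form an irreducible family, so they lie on this component. The last assertion follows from Lemma 4.2.3, applied at a general point. ∎

## 5. Counting and geometry of the components

It remains to show that every label is realized, to check that no component has been missed, and to examine the constants $\beta_h$.

### 5.1. Serre weights

In this subsection $\bar\rho$ is semisimple. We apply the conventions of [BDJ] to the dual representations. Let $\sigma(\tau^\vee)$ be the type for $\mathrm{GL}_2(\mathcal O_F)$ attached to $\tau^\vee$. Let $m_\sigma$ be the multiplicity of a Serre weight $\sigma$ in the reduction of
$$\sigma(\tau^\vee)\otimes\bigotimes_h(\operatorname{Sym}^{k_h-1})^{\varphi^{m-1-h}}.$$

**Theorem 5.1.1** ([GK, Thm. A], [EG, §8.6]). *There are integers $\mu_\sigma\ge0$, positive exactly for the Serre weights of $\bar\rho^\vee$, such that for all regular weights and all types, the Hilbert–Samuel multiplicity satisfies $\operatorname{mult}(R/\varpi)\ge\sum_\sigma m_\sigma\mu_\sigma$.*

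**Proposition 5.1.2.** *We have $\sum_\sigma m_\sigma=\sum_J2^{|\Sigma(J)|}$, where $\sigma$ runs over the Serre weights of $\bar\rho^\vee$ and $J$ over the labels of $\bar\rho$.*

*Proof.* For $h\in\mathbb Z/2f$, put $\vartheta_h=\theta(p^{-h-1}/e)$. Then $\vartheta_h^p=\vartheta_{h-1}$. For a $2f$-periodic sequence of integers $(l_h)$,
$$\theta\Big(\sum_{i\ge0}l_ip^{-i-1}\Big)=\prod_{h\bmod 2f}\vartheta_h^{l_h}.\tag{5}$$

*The weights.* An *orientation* is a sequence $o_h\in\{1,2\}$, with $o_{h+f}=o_h$ if $\bar\rho$ is reducible and $o_{h+f}=3-o_h$ otherwise. Define $\tilde c_h\in\{c_h,1-c_h\}$ by $\theta(\tilde c_h/p^h)=\chi_{3-o_h}/\chi_{o_h}$. Put $b_h=p\tilde c_h-\tilde c_{h+1}$ if $o_h=o_{h+1}$, and $b_h=p\tilde c_h+\tilde c_{h+1}$ otherwise. These are $f$-periodic integers in $[99,p-99]$. Set
$$g_h^{(i)}=\sum_{n\ge0,\ o_{h+n}=i}b_{h+n}\,p^{-n-1},\qquad\text{so that}\qquad g_h^{(o_h)}-g_h^{(3-o_h)}=\tilde c_h.$$
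The character $\lambda=\chi_i^{-1}\theta(-g_h^{(i)}/p^h)$ is independent of $i$ and $h$, and $\lambda^q=\lambda$. By the recipe of [BDJ], the weights of $\bar\rho^\vee$ are the
$$\sigma_o=(\lambda\circ\det)\otimes\bigotimes_{h\bmod f}(\operatorname{Sym}^{b_h-1})^{\varphi^{-h-1}}.$$
By genericity, these $2^f$ weights are distinct [BP, §11].

*The multiplicities.* Let $\mathcal T\subset\mathrm{GL}_2(\mathbb F_q)$ be the split torus if $\tau$ is principal, and the non-split torus otherwise. Let $\mathsf x,\mathsf y$ be its eigenvalue characters, and $\xi$ the character given by $\bar\tau^\vee$. Let $\mathrm{DL}(\xi)$ be the Deligne–Lusztig character, normalized to have positive degree.

The Brauer character of $\sigma(\tau^\vee)$ is $\mathrm{St}^m\cdot\mathrm{DL}(\xi)$. Indeed, both have degree $(q\pm1)q^m$ and the same central character, and both vanish on the regular elements of the other torus. On regular elements of $\mathcal T$, both equal $\xi+\xi^w$ in the principal case and $(-1)^{m+1}(\xi+\xi^w)$ in the cuspidal case, where $\xi^w$ is the Weyl conjugate. This follows from the formula for an induced character, together with [BH, §19] in the cuspidal case.

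On semisimple elements, $\mathrm{St}^m$ agrees with $\bigotimes_h(\operatorname{Sym}^{p^m-1})^{\varphi^{-h-1}}$. The projective cover of $\sigma_o$ has character
$$\mathrm{St}\cdot\lambda(\mathsf{xy})\prod_h\big(\mathsf x^{b_h-p}+\mathsf y^{b_h-p}\big)^{\varphi^{-h-1}}$$
by [BP, §3]. Also $\mathrm{St}\cdot\mathrm{DL}(\xi)=\operatorname{Ind}_{\mathcal T}\xi$. So, by Frobenius reciprocity, $m_{\sigma_o}$ is the number of families $(l_h,s_h)_{0\le h<f}$, with $0\le l_h<p^mk_h$ and $s_h\in\{0,1\}$, such that on $\mathcal T$
$$\xi\cdot\prod_h\Big(\mathsf x^{\,l_h+s_h(p-b_h)}\,\mathsf y^{\,p^mk_h-1-l_h+(1-s_h)(p-b_h)}\Big)^{p^{-h-1}}=\lambda(\mathsf{xy}).$$
Extend such a family by $(l_{h+f},s_{h+f})=(l_h,s_h)$ in the principal case, and by $(p^mk_h-1-l_h,\,1-s_h)$ in the cuspidal case. The condition becomes
$$\lambda\bar\eta=\prod_{h\bmod2f}\vartheta_h^{\,l_h+s_h(p-b_h)}.\tag{6}$$
In the principal case this is the condition on $\mathsf x$. The condition on $\mathsf y$ then follows from the hypothesis on determinants.

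*The bijection.* Fix $o$. For a prelabel $J$, put $s_h=1$ if $\iota_h=o_h$ and $s_h=0$ otherwise. Put also $\tilde\jmath_h=j_h-g_h^{(\iota_h)}$. Then $\theta(\tilde\jmath_h/p^h)=\lambda\bar\eta$ for all $h$. Hence
$$l_h=p\tilde\jmath_h-\tilde\jmath_{h+1}+s_hb_h-s_{h+1}$$
is an integer, and (6) holds by (5). Direct substitution gives
$$n_h=\begin{cases}l_h+s_{h+1}&\text{if }\iota_h=\iota_{h+1},\\ l_h+s_{h+1}+(1-2s_{h+1})\tilde c_{h+1}\in(l_h,l_h+1)&\text{otherwise}.\end{cases}$$
These formulas match the periodicity of $J$ with that of $(l,s)$, and the construction is reversible. So prelabels correspond bijectively to the solutions of (6) with $l_h\in\mathbb Z$.

The inequality $0\le l_h<p^mk_h$ holds in exactly three cases:

- $0<n_h<p^mk_h$;
- $n_h=0$ and $s_{h+1}=0$;
- $n_h=p^mk_h$ and $s_{h+1}=1$.

For fixed $J$, the vector $(s_1,\dots,s_f)$ runs through $\{0,1\}^f$ as $o$ varies. So a label is counted for $2^{|\Sigma(J)|}$ orientations, and any other prelabel for none. ∎

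### 5.2. The list of components

We now prove the bijection of Theorem 2.2.1.

*The semisimple case.* Non-degenerate lifts are dense. So by §4.3, the components are exactly the $\operatorname{Spec}R_J$ with $J$ realized. Multiplicities add over components, and $\operatorname{mult}(R_J/\varpi)=2^{|\Sigma(J)|}$. Theorem 5.1.1 and Proposition 5.1.2 give
$$\sum_{J\text{ realized}}2^{|\Sigma(J)|}=\operatorname{mult}(R/\varpi)\ge\sum_{J\text{ label}}2^{|\Sigma(J)|}.$$
Hence every label is realized. As a by-product, the inequality of Theorem 5.1.1 is an equality for these rings.

*The non-split case.* Every label of $\bar\rho$ is a label of $\bar\rho^{\rm ss}$. It is therefore realized, and gives a component by Proposition 4.3.2. It remains to show that each non-degenerate lift $T\subset V$ lies on one of these components.

Over a ramified extension of $E$, the space $V$ has a lattice with split reduction. This lattice is a point $(x_h,y_h,\Pi)$ of some $S_J$. Some variable $x_h$ must be present. Otherwise the system would be lower triangular, and $\bar\rho$ would have a subrepresentation with character $\chi_2$.

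Choose $a$ with $\min_h\operatorname{val}(ax_h)=0$. The point $(ax_h,y_h/a,\Pi)$ is a lattice $T'$ in the same space $V$, since conjugating all pairs by one diagonal matrix does not change the gluing. By Lemma 1.3.3, its reduction is non-split, and its socle has character $\chi_1$.

Scale $T'$ so that $T'\subset T$ and $T'\not\subset\varpi T$. The nonzero map $\bar T'\to\bar T$ cannot factor through $\chi_2$, so $T'=T$. By Lemma 1.3.3, $x_h$ is then present for every $h$ in the support of $\bar\rho$. So $J$ is a label of $\bar\rho$, and $T$ lies on $\operatorname{Spec}R_J$. ∎

**Corollary 5.2.1.** *Let $\bar\rho$ be irreducible, and fix a determinant compatible with $(\mathbf k,\tau,\bar\rho)$. The rigid space of unframed deformations is the disjoint union, over the labels $J$, of products of $|\Sigma(J)|$ open annuli and $f-|\Sigma(J)|$ open discs.*

*Proof.* The unframed components are the slices with $z_2$ fixed in Proposition 4.3.2. On such a slice, the determinant varies by an unramified character. Modulo $\varpi$, its value at Frobenius is a constant times $z_1^{\pm1}$, because (3) has determinant $1$. So fixing the determinant eliminates $z_1$. The union is disjoint because the generic fibre is regular. ∎

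### 5.3. The thickness of the annuli

The next statement completes the proof of Theorem 2.2.1, with $a_h=\operatorname{val}(\beta_h)$.

**Proposition 5.3.1.** *If $0<n_h<p^mk_h$, then $\beta_h\in F'(\zeta)$. We have $\operatorname{val}(\beta_h)=1$ if and only if $n_h\notin p\mathbb Z_{(p)}$.*

*Proof.* After rescaling $v$, the Hodge line defining $\mathcal M_h$ is rational over $F'(\zeta)$. So $\mathcal M_h$ and the lines spanned by the frames are defined over that field. Normalize the pair $(N,M)=(N_h,M_h)$ by $x_h=1$, so that $y_h=\beta_h$. By the argument of Lemma 4.1.2 this pair is unique, so it is defined over $F'(\zeta)$.

Write $Y=Y_{h+1}$ and $c=c_{h+1}$. Let $C$ be the matrix (4), and let $[a]$ denote the coefficient of $Y^a$. Proposition 4.3.1 gives
$$N\equiv\begin{pmatrix}1&Y^{-c}\\0&1\end{pmatrix}\pmod\pi,\qquad N_{21}\equiv\beta_hY^{c-1}\pmod{\pi^2}.$$
Also $D_h\equiv1\pmod{(\pi,Y^p)}$. The left side of (4), together with (1), therefore gives
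$$C_{11}[1]\equiv0,\quad C_{12}[1-c]\equiv c\pmod\pi,\qquad C_{21}[c]\equiv(1-c)\beta_h\pmod{\pi^2}.\tag{7}$$

Now consider the right side of (4). We have $w_r(D_{h+1})\ge0$ at $r=p^{h+1}/3$, and the negative exponents of $D_{h+1}$ are at most $-1$. Estimating at $r=p^{h+1}/10$ shows that discarding these negative terms changes the coefficients $C[a]$, for $a\le1$, by elements of valuation at least $(p-1)(\frac13-\frac15)>2$. We may therefore assume that
$$MC=\big(\operatorname{diag}(\alpha_1,\alpha_2)+\operatorname{diag}(\alpha'_1,\alpha'_2)Y+\cdots\big)\,\gamma(M),$$
with (7) still valid.

Lemma 3.1.2 gives $\operatorname{val}(\alpha_1-\alpha_2)=1$. Since $p$ divides $K_{h+1}$, we also have $\alpha'_1\equiv\pm n_h\pmod\pi$. The constant term of $C$ is $\operatorname{diag}(\alpha_1,\alpha_2)$. The coefficient of $Y^{1-c}$ at position $(1,2)$ gives
$$M_{12}[1-c]\cdot\big(\alpha_1-\alpha_2+O(p)\big)=C_{12}[1-c].$$
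As $c$ is a $p$-adic unit, $M_{12}[1-c]$ has valuation $-1$. The coefficient of $Y$ at position $(1,1)$ gives
$$C_{11}[1]+M_{12}[1-c]\;C_{21}[c]=\alpha'_1+O\big(p\,M_{11}[1]\big).$$
The error term has positive valuation, because $\operatorname{val}M_{11}[1]\ge-(p-1)/10$. By (7),
$$M_{12}[1-c]\cdot(1-c)\,\beta_h\equiv\pm n_h\pmod\pi.$$
Since $1-c$ is a $p$-adic unit, $\beta_h/\pi$ is a unit exactly when $n_h$ is. ∎
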